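\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\del}{\partial}
\newcommand{\dOmega}{{\del\Omega}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\eps}{\epsilon}
\newcommand{\add}{\mathrel{{+}{=}}}
\newcommand{\sub}{\mathrel{{-}{=}}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Spherical isoperimetry and unique geodesics]
{Spherical isoperimetry and the limits of unique geodesics}
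\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kloeckner and Kuperberg proved that a compact manifold $\Omega$ of dimension
$2$ or $4$, with unique geodesics and curvature $K \le 1$, satisfies the
isoperimetric inequality of the unit sphere up to the volume of a hemisphere.
They conjectured the same in all dimensions. We prove the inequality in every
dimension for convex $\Omega$, and more generally for orientable domains in
$\CAT(1)$ manifolds. It follows from a sharp filling inequality in $\CAT(1)$
spaces, which we deduce from the recent $\CAT(0)$ filling theorem of OpenAI
and Lytchak.

Without convexity, we disprove the conjecture in every dimension $n \ge 11$.
For unique geodesics and $K \le 0$, the best isoperimetric constant is smaller
than the Euclidean one by a factor of order $\sqrt n$. The version for
$K \le -1$ is false in every dimension $n \ge 2$: the bound
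$|\dOmega| \ge c|\Omega|/\log|\Omega|$ is optimal up to the constant.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This article concerns the isoperimetric inequality under an upper bound on
sectional curvature, outside the setting of Cartan--Hadamard manifolds.
We begin with a special case of two of the main results
(Theorems~\ref{th:positive} and \ref{th:shell}).

\begin{theorem}\label{th:first}
Let $\Omega$ be a compact, connected Riemannian $n$-manifold with boundary,
$n \ge 2$, with unique geodesics and sectional curvature $K \le 1$. Assume
that its volume is at most that of a unit hemisphere. If $\dOmega$ is convex,
then $\dOmega$ has at least as much volume as the boundary of the spherical
cap whose volume is that of $\Omega$. For every $n \ge 11$, this becomes
false if convexity is dropped.
\end{theorem}

As in \cite{KK}, \emph{unique geodesics} means that no two points are joined
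by more than one solution of the geodesic equation that stays in $\Omega$.
The boundary is \emph{convex} if its second fundamental form is non-negative,
with the sign that it has for a round ball.

\subsection{The Cartan--Hadamard conjecture and its extensions}

Write $|\cdot|$ for volume. Let $X_{n,\kappa}$ be the complete, simply
connected $n$-manifold of constant curvature $\kappa$, and let
$I_{n,\kappa}(V)$ be the boundary volume of a ball of volume $V$ in it.
The generalized Cartan--Hadamard conjecture asserts that
\begin{equation}\label{e:sharp}
|\dOmega| \ge I_{n,\kappa}(|\Omega|)
\end{equation}
for every domain $\Omega$ in a complete, simply connected $n$-manifold with
$K \le \kappa \le 0$. The classical cases are $n=2$, by Weil \cite{Weil} and
Bol \cite{Bol}; $n=3$, by Kleiner \cite{Kleiner}; and $n=4$ with $\kappa=0$,
by Croke \cite{Croke}. Kloeckner and Kuperberg \cite[Thm.~1.5]{KK} treated
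$n=4$ and $\kappa<0$ under an explicit smallness condition.

The conjecture was settled in 2026. Chen, Ghomi, and Wang \cite{CGW} proved it
for $\kappa=0$ and $n \le 9$, and OpenAI \cite{OAI1} proved it for all $n$ and
all $\kappa \le 0$. Agnoletto, Da Silva, Nardulli, and Resende \cite{ADNR}
determined the equality case for all $\kappa \le 0$. OpenAI \cite{OAI2} also
proved the sharp Euclidean filling inequality in proper $\CAT(0)$ spaces, and
Lytchak \cite{Lytchak} extended it to complete ones.

These theorems assume $\kappa \le 0$ and an ambient space. The first main
theorem of \cite{KK} assumes neither. It states that \eqref{e:sharp} holds
when $n \in \{2,4\}$ and $\kappa \ge 0$, if $\Omega$ has unique geodesics,
$K \le \kappa$, and $|\Omega| \le |X_{n,\kappa}|/2$; the curvature bound can
even be weakened to a bound on Jacobians \cite[Thm.~1.4]{KK}. For $\kappa>0$
in general dimension, the closest earlier result that we know is that of
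Morgan and Johnson \cite{MJ}, for volumes below a threshold that depends on
the ambient manifold. The following is Conjecture~1.3 of \cite{KK} when
$\kappa>0$; its extension to non-positive bounds is also raised there.

\begin{conjecture}[Kloeckner--Kuperberg]\label{c:kk}
A compact $n$-manifold $\Omega$ with boundary, with unique geodesics, with
$K \le \kappa$, and with $|\Omega| \le |X_{n,\kappa}|/2$, satisfies
\eqref{e:sharp}.
\end{conjecture}

\subsection{Main results}

\subsubsection{The positive case}

For $\kappa>0$, the analogue of a Cartan--Hadamard manifold is a complete
$\CAT(\kappa)$ manifold. There are two basic classes of examples.
\begin{itemize}
\item Complete manifolds without boundary, with $K \le \kappa$ and
injectivity radius at least $\pi/\sqrt\kappa$.
\item Compact, connected manifolds with convex boundary, with $K \le \kappa$
and unique geodesics.
\end{itemize}

\begin{theorem}\label{th:positive}
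Let $M$ be a complete, connected Riemannian $n$-manifold, possibly with
boundary, which is $\CAT(\kappa)$ with $\kappa>0$ and $n \ge 2$. Every
orientable domain $\Omega \subseteq M$ with $|\Omega| \le |X_{n,\kappa}|/2$
satisfies $|\dOmega| \ge I_{n,\kappa}(|\Omega|)$.
\end{theorem}

Here $\dOmega$ includes any part that lies in $\del M$. A manifold in the
second class is contractible, so that all of its domains are orientable.
Taking $\Omega=M$ gives the first half of Theorem~\ref{th:first}. In the
first class, $\Omega$ need not have unique geodesics. In dimensions $2$ and
$4$, therefore, neither Theorem~\ref{th:positive} nor \cite[Thm.~1.4]{KK}
contains the other.

Theorem~\ref{th:positive} is the codimension zero case of a filling inequality.
Let $\omega_n$ be the volume of the unit $n$-sphere, and let $\mass$ denote
the mass of a current.

\begin{theorem}\label{th:fill}
Let $Y$ be a complete $\CAT(1)$ space and let $n \ge 2$. Let $Z$ be a
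compactly supported integral $(n-1)$-cycle in $Y$ with
\[ \mass(Z) = \omega_{n-1}\sin(r)^{n-1}, \qquad 0<r<\pi/2. \]
Then $Z = \del S$ for a compactly supported integral current $S$ with
\[ \mass(S) \le \omega_{n-1}\int_0^r \sin(x)^{n-1}\,\dd x. \]
\end{theorem}

Spherical caps attain the bound.

\subsubsection{Equality cases}

\begin{theorem}\label{th:equality}
If equality holds in Theorem~\ref{th:positive} and
$0<|\Omega| < |X_{n,\kappa}|/2$, then $\Omega$ is isometric to a ball in
$X_{n,\kappa}$.
\end{theorem}

\subsubsection{Counterexamples in high dimensions}

One would like to remove the ambient manifold from Theorem~\ref{th:positive}
and obtain Conjecture~\ref{c:kk} in full. This cannot be done.

\begin{theorem}\label{th:shell}
Conjecture~\ref{c:kk} is false for every $n \ge 11$ and every $\kappa \in \R$.
There are counterexamples with constant curvature $\kappa$ and arbitrarily
small volume.
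\end{theorem}

The size of the failure can be determined up to a constant factor. Let
$\gamma_n$ be the infimum of $|\dOmega|/I_{n,0}(|\Omega|)$ over compact
$n$-manifolds with boundary that have unique geodesics and $K \le 0$.
The results of \cite{Croke,KK} give $\gamma_2=\gamma_4=1$.

\begin{theorem}\label{th:order}
As $n \to \infty$,
\[ \sqrt{2\pi}-o(1) \le \sqrt{n}\,\gamma_n \le 8\coth(1)+o(1). \]
\end{theorem}

The lower bound comes from Croke's non-sharp inequality \cite{Croke}. The
upper bound shows that his constant has the correct order for manifolds with
unique geodesics, although it is far from optimal in Cartan--Hadamard
manifolds.

\subsubsection{The negative case}

A domain in a Cartan--Hadamard manifold with $K \le -1$ satisfies Yau's
inequality $|\dOmega| \ge (n-1)|\Omega|$ \cite{Yau}. With only unique
geodesics, there is no linear inequality at all, even for surfaces.

\begin{theorem}\label{th:negative}
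For every $n \ge 2$ there are constants $c,C>0$ with these properties.
\begin{enumerate}
\item If $\Omega$ is a compact $n$-manifold with boundary, with unique
geodesics, $K \le -1$, and $|\Omega| \ge 2$, then
$|\dOmega| \ge c|\Omega|/\log|\Omega|$.
\item There are connected such $\Omega$, with $K=-1$ and arbitrarily large
volume, for which $|\dOmega| \le C|\Omega|/\log|\Omega|$.
\end{enumerate}
In particular, Conjecture~\ref{c:kk} is false for every $\kappa<0$ and every
$n \ge 2$.
\end{theorem}

The first part follows quickly from an integral inequality in \cite{KK}.
The new content is the second part.

We do not decide Conjecture~\ref{c:kk} when $\kappa \ge 0$ and $n=3$ or
$5 \le n \le 10$.

\subsection{The methods}

Theorems~\ref{th:shell} and \ref{th:order} use shells. In high dimensions, a
thin shell holds most of the volume of a ball but has only short chords, a
fact that also appears in work of Elboim and Klartag \cite{EK}. We can thus
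take a quotient of a shell without losing unique geodesics.

For Theorem~\ref{th:negative}, we build a branched cover of a closed hyperbolic
manifold whose sheets carry a counter. The counter is forced to make a full
turn along every long geodesic, so that obstacles on a small fraction of the
sheets stop all of them. Two ideas are borrowed from computer science: marking
a string by the extrema of a sliding window \cite{SWA}, and computing with
registers whose initial contents are unknown \cite{BC,BCKLS}.

For Theorem~\ref{th:fill}, we solve the Plateau problem in the Euclidean cone
over $Y$ and project the solution back to $Y$. In the model case, this fills
a sphere by a flat disk and projects the disk to a cap. The deep input is the
theorem of \cite{OAI2,Lytchak}, which we use without proof. We combine it with
the monotonicity identity for minimal surfaces to control the projection.
The counterexamples do not depend on that theorem.

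\section{Conventions}

\subsection{Basic conventions}

Domains are compact with smooth boundary. The Riemannian measure of $\Omega$
is $\nu_\Omega$. The unit ball in $\R^n$ has volume
$\beta_n = \omega_{n-1}/n$, so that
\[ I_{n,0}(V) = n\beta_n^{1/n}V^{(n-1)/n}. \]
See \cite{BH} for $\CAT(\kappa)$ spaces.

The two classes listed before Theorem~\ref{th:positive} are $\CAT(\kappa)$
for standard reasons. Both are locally $\CAT(\kappa)$; see \cite{ABB} for the
case with boundary. When the boundary is convex, shortest paths solve the
geodesic equation. In both classes, then, points at distance less than
$\pi/\sqrt\kappa$ are joined by a unique shortest path. A proper, locally
$\CAT(\kappa)$ length space with this property is $\CAT(\kappa)$
\cite[Ch.~II.4]{BH}.

\subsection{Geodesic integrals}

Suppose that $\Omega$ is compact, with unique geodesics and
$K \le \kappa \in \{0,-1\}$. Let $s(\ell) = \ell^{n-1}$ if $\kappa=0$ and
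$s(\ell) = \sinh(\ell)^{n-1}$ if $\kappa=-1$, and let $s^{(-2)}$ be the
second antiderivative that vanishes to second order at $0$. By
\cite[Sec.~5]{KK}, the Liouville measure $\mu$ on oriented maximal geodesics,
with length function $\ell$, satisfies
\begin{align*}
\int \dd\mu &= \beta_{n-1}|\dOmega|, &
\int \ell\,\dd\mu &= \omega_{n-1}|\Omega|, \\
\int s(\ell)\,\dd\mu &\le |\dOmega|^2, &
\int s^{(-2)}(\ell)\,\dd\mu &\le |\Omega|^2.
\end{align*}
The equalities are Santal\'o's. The first inequality is Croke's, with two
secant factors discarded, and the second generalizes one of Teufel.
Jensen's inequality gives
\begin{equation}\label{e:jensen}
\beta_{n-1}s(\bar\ell) \le |\dOmega|, \qquad
\omega_{n-1}\frac{s^{(-2)}(\bar\ell)}{\bar\ell} \le |\Omega|, \qquad
\text{where } \bar\ell = \frac{\omega_{n-1}|\Omega|}{\beta_{n-1}|\dOmega|}.
\end{equation}

\subsection{Currents}\label{s:currents}

We use the integral currents of Ambrosio and Kirchheim \cite{AK}, and write
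$\|T\|$ for the mass measure of $T$. We need two theorems about them.

\begin{theorem}[OpenAI \cite{OAI2}, Lytchak \cite{Lytchak}]\label{th:cat0}
If $Z$ is an integral $(n-1)$-cycle in a complete $\CAT(0)$ space and
$n \ge 2$, then the infimum of $\mass(T)$ over integral currents $T$ with
$\del T=Z$ is at most
\[ \beta_n\big(\mass(Z)/\omega_{n-1}\big)^{n/(n-1)}. \]
\end{theorem}

\begin{theorem}[Wenger \cite{Wenger}]\label{th:plateau}
If $Z$ also has compact support, then the infimum is attained by a current
with compact support.
\end{theorem}

We also use three standard facts about an integral $n$-current $T$ in a
$\CAT(0)$ space. See \cite[Secs.~4, 5, 9]{AK}, and \cite[Sec.~2]{OAI2} for
the exact constants.
\begin{enumerate}
\item $T$ is carried by countably many bi-Lipschitz charts whose metric
differentials are Euclidean. Thus $T$ has a Euclidean tangent space at
$\|T\|$-almost every point.
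\item If the squared metric differential of a Lipschitz map $f$ is a
quadratic form $G_f$ on almost all of these tangent spaces, then
\begin{equation}\label{e:push}
\|f_\#T\| \le f_\#\big(\sqrt{\det G_f}\,\|T\|\big).
\end{equation}
\item Let $t$ be a Lipschitz function whose tangential gradient has norm
$\theta$. For almost every $s$, the current $T \res \{t<s\}$ is integral.
The slices $T_s = \del(T\res\{t<s\}) - (\del T)\res\{t<s\}$ are supported in
$\{t=s\}$ and satisfy
\begin{equation}\label{e:slice}
\int \|T_s\|\,\dd s \le \theta\|T\|.
\end{equation}
Moreover $\theta=0$ almost everywhere on each level set of $t$.
\end{enumerate}

\section{Shells and their quotients}

\subsection{Proof of Theorem~\ref{th:shell}}

First take $\kappa=0$. For $1/\sqrt2<\rho<1$, let
\[ A = \{x \in \R^n : \rho \le |x| \le 1\}, \qquad \Omega = A/\{\pm1\}. \]
The action is free, so $\Omega$ is a compact flat manifold with smooth
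boundary. If the segment from $x$ to $y$ lies in $A$, then so does its
midpoint, and
\[ \frac12 < \rho^2 \le \Big|\frac{x+y}2\Big|^2
    \le \frac12 + \frac{\langle x,y\rangle}2. \]
Hence $\langle x,y\rangle>0$. A geodesic in $\Omega$ from the class of $x$ to
the class of $y$ lifts to a segment from $x$ to $y$ or to $-y$, and at most
one of these segments lies in $A$. So $\Omega$ has unique geodesics.

We have $|\dOmega| = \omega_{n-1}(1+\rho^{n-1})/2$ and
$|\Omega| = \beta_n(1-\rho^n)/2$. Therefore
\[ \Big(\frac{|\dOmega|}{I_{n,0}(|\Omega|)}\Big)^n
    = \frac12 \cdot \frac{(1+\rho^{n-1})^n}{(1-\rho^n)^{n-1}}. \]
The logarithm of the last fraction is at most
\[ n\rho^{n-1} + \frac{(n-1)\rho^n}{1-\rho^n}. \]
At $\rho=1/\sqrt2$, both terms decrease with $n$ for $n \ge 11$, and at $n=11$
their sum is less than $0.57 < \log 2$. So $\Omega$ violates \eqref{e:sharp}
when $n \ge 11$ and $\rho$ is close to $1/\sqrt2$.

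For general $\kappa$, use a projective chart of $X_{n,\kappa}$, gnomonic if
$\kappa>0$ and Klein if $\kappa<0$. Its geodesics are straight, and its metric
is invariant under $x \mapsto -x$ and Euclidean at the origin. By the same
argument, $\Omega_\eps = (\eps A)/\{\pm1\}$ has unique geodesics in this
metric. As $\eps \to 0$, the ratio
$|\del\Omega_\eps|/I_{n,\kappa}(|\Omega_\eps|)$ converges to the Euclidean
ratio above, which is less than $1$. \qed

\subsection{Proof of Theorem~\ref{th:order}}

The first inequality in \eqref{e:jensen}, with $\kappa=0$, says that
$|\dOmega|^n \ge \omega_{n-1}^{n-1}\beta_{n-1}^{2-n}|\Omega|^{n-1}$. Thus
\[ \gamma_n^n \ge n^{1-n}(\omega_{n-1}/\beta_{n-1})^{n-2}. \]
Since $\omega_{n-1}/\beta_{n-1} \sim \sqrt{2\pi n}$, the lower bound follows.

For the upper bound, we use the shell between two horospheres. Put $m=n-1$
and $H=\sqrt{1+4/m}$. In the half-space model, with metric
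$(|\dd x|^2+\dd z^2)/z^2$, let
\[ \Omega = (\R^m/\Lambda) \times [1,H], \]
where $\Lambda$ is a lattice to be chosen.

A geodesic in $\R^m \times [1,H]$ is either vertical or an arc of a semicircle
of some radius $R$ centered on $z=0$. Its horizontal displacement is at most
$2\sqrt{R^2-1}$ if $R \le H$, and at most
$\sqrt{R^2-1}-\sqrt{R^2-H^2}$ if $R>H$. In every case it is at most
$2\sqrt{H^2-1} = 4/\sqrt m$. Two geodesics in $\Omega$ with the same endpoints
lift to geodesics with a common initial point, whose final points differ by a
vector in $\Lambda$ of length at most $8/\sqrt m$. So $\Omega$ has unique
geodesics if the nonzero vectors of $\Lambda$ have length at least
$\lambda = (1+1/m)\,8/\sqrt m$. By the Minkowski--Hlawka theorem
\cite{Hlawka}, there is such a lattice with covolume $D \le \beta_m\lambda^m$.

Now $|\dOmega| = D(1+H^{-m})$ and $|\Omega| = D(1-H^{-m})/m$, while
$H^{-m} \to e^{-2}$. Consequently
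\[ \frac{|\dOmega|}{I_{n,0}(|\Omega|)}
    = \frac{|\dOmega|}{n|\Omega|}\Big(\frac{|\Omega|}{\beta_n}\Big)^{1/n}
    \le \frac{1+H^{-m}}{1-H^{-m}}
        \Big(\frac{\beta_m\lambda^m}{m\beta_n}\Big)^{1/n}
    = \frac{8\coth(1)+o(1)}{\sqrt n}. \]
This proves the upper bound. \qed

\section{Geodesics and counters}

This section proves Theorem~\ref{th:negative}. For the first part, take
$\kappa=-1$ in \eqref{e:jensen}. Since $s^{(-2)}(\ell)/\ell$ grows
exponentially, $\bar\ell$ is at most a constant times $\log|\Omega|$ when
$|\Omega| \ge 2$. This is the stated bound. The rest of the section is the
construction for the second part.

\subsection{The base manifold}

There is a closed hyperbolic $n$-manifold $M_0$ with connected finite covers
$M$ of arbitrarily large volume such that
$\inj(M) \ge c_0\log|M|$, for a fixed $c_0>0$. Congruence covers of a compact
arithmetic orbifold have this property \cite{Murillo}. To make them cover a
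common manifold, intersect their groups with a fixed torsion-free subgroup of
finite index.

Fix a triangulation of $M_0$ by convex geodesic simplices of diameter at most
$1$, and lift it to $M$. In this section, $C$ denotes constants that depend
only on $M_0$, its triangulation, and $c_0$. Let
$k = \lfloor(\inj(M)-7)/3\rfloor$, so that
\begin{equation}\label{e:base}
\inj(M) > 3k+6, \qquad |M| \le e^{Ck}.
\end{equation}
We assume throughout that $k$ is sufficiently large. A \emph{facet} is an
$(n-1)$-simplex. Let $\Sigma$ be the $(n-2)$-skeleton, and let $N$ be its
closed neighborhood of radius $\delta=1/k$.

\subsection{Signs}

Number the $n$-simplices of $M$ in any order. A complete geodesic tangent to a
facet meets $\Sigma$ within distance $1$. So a geodesic that avoids $\Sigma$
crosses facets transversely, except possibly within distance $1$ of its ends.
It spends time at most $1$ in each simplex that it visits.

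Call a unit vector $v$ based on a facet \emph{good} if its geodesic avoids $N$
during the time interval $[-k-2,k+2]$. In that case, consider the $k$ simplices
visited just before time $0$ and the $k$ visited just after. They are distinct,
because they are convex and lie in an embedded ball of radius $k+1$. Define
$\sgn(v)=+1$ if the highest-numbered of them comes after time $0$, and
$\sgn(v)=-1$ if it comes before. Then
\begin{equation}\label{e:odd}
\sgn(-v) = -\sgn(v).
\end{equation}

\begin{lemma}\label{l:run}
If $k$ consecutive facet crossings of a geodesic are good, then at least $k/4$
consecutive ones among them have the same sign.
\end{lemma}

\begin{proof}
Let the $i$th crossing lead from $\sigma_i$ to $\sigma_{i+1}$. Its sign is
determined by the window $\sigma_{i-k+1},\dots,\sigma_{i+k}$. Suppose that
crossing $i$ is positive and crossing $i+1$ is negative. The maximum of the
first window has index at least $i+1$, and that of the second has index at most
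$i+1$. Each maximum then lies in both windows, so both are $\sigma_{i+1}$.
Hence $\sigma_{i+1}$ has a higher number than every other $\sigma_j$ with
$|j-(i+1)| \le k$. This cannot hold for two indices that differ by at most
$k$. So our $k$ signs change from $+$ to $-$ at most once, and they form at
most four constant runs.
\end{proof}

For each facet $F$, choose Klein coordinates $(y,x_n)$ centered at a point of
$F$, with $F \subseteq \{x_n=0\}$. The \emph{slab} of $F$ is
$F \times [0,k^{-2}]$. We use the height $t=k^2x_n \in [0,1]$, so that $F$
is the bottom of its slab.

The side $\del F \times [0,k^{-2}]$ lies within $Ck^{-2}$ of $\Sigma$, and hence
in $N$. A point in two slabs is within $Ck^{-2}$ of two facets. It is then
within $Ck^{-2}$ of their intersection, with a larger $C$, so it also lies
in $N$. Thus, away from its ends, a geodesic that avoids $N$ passes through the
slabs one at a time, between bottom and top, with one passage for each facet
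crossing. A passage is a straight segment
\[ y(t) = (1-t)y_0+ty_1, \qquad (y_0,y_1) \in F \times F. \]
Let $v(y_0,y_1)$ be its upward unit tangent vector at $t=0$.

\begin{lemma}\label{l:fourier}
There is an integer $J \le e^{Ck}$ with the following property. For each facet
$F$, there are affine functions $\phi_1,\dots,\phi_J$ of $(y_0,y_1)$ and numbers
$a_1,\dots,a_J \in [-1,1]$ such that
\[ \Big|\sgn(v(y_0,y_1)) - \sum_{j=1}^J a_j\cos\phi_j(y_0,y_1)\Big|
    \le \frac18 \]
whenever $v(y_0,y_1)$ is good.
\end{lemma}

\begin{proof}
Take two good pairs at distance at most $e^{-2k}$, and join them by a segment
in $F \times F$. The corresponding unit vectors are within $Ck^2e^{-2k}$ of
each other. Their geodesics therefore stay within $Ck^2e^{-k}<\delta$ of each
other during $[-k-2,k+2]$, and they all avoid $\Sigma$. By transversality, the
list of $2k$ simplices is constant in this family. So the two good pairs have
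the same sign.

It follows that $\sgn \circ\, v$ is $2e^{2k}$-Lipschitz on the set of good
pairs, which lies in $[-1,1]^{2n-2}$. Extend it to a function
$(\R/4\Z)^{2n-2} \to [-1,1]$ with the same Lipschitz constant. The Fej\'er mean
of degree $d = \lceil e^{3k}\rceil$ in each variable approximates the
extension uniformly, with error at most $Ce^{2k}\log(d)/d \le 1/8$. It has at
most $(2d+1)^{2n-2}$ terms, with coefficients of modulus at most $1$. Take
real parts.
\end{proof}

\subsection{A program for each slab}

A \emph{state} is a triple
\[ (u,z,c) \in \R/2\pi\Z \times \R/k\Z \times \R/\Z. \]
The last coordinate is the counter. We read $z$ as a real number in $[0,k)$,
and we write $u \add \lambda$ for the operation that adds $\lambda$ to $u$.
An \emph{instruction} is an operation of one of the three forms
\[ u \add \lambda(y), \qquad z \add \pm g(u), \qquad c \add a\,z\,g(u), \]
where $\lambda$ is an affine function on $F$, $g \in \{\cos,\sin\}$, and
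$|a| \le 1$. A \emph{program} is a list of $G$ instructions, placed at the
heights $t_i=i/(G+1)$ of a slab. An upward passage executes them in order, with
$y=y(t_i)$ in the $i$th instruction.

In the \emph{rounded program} with parameter $Q$, we restrict each of the three
circles to its subgroup of order $Q$, and we round each increment down to that
subgroup. An instruction changes one coordinate by an amount that does not
depend on that coordinate. So for each $y$, a rounded instruction is a
permutation of the $Q^3$ states. Set $h=8/k$.

\begin{lemma}\label{l:program}
There is an integer $Q$ with $k^2 \le Q \le e^{Ck}$, and a rounded program for
each slab, with the following property. If an upward passage has good tangent
vector $v$ and begins in a state with $z \in [2,k-2]$, then it changes $c$ by
$h\sgn(v)$ plus an error of absolute value at most $h/4$.
\end{lemma}

\begin{proof}
We first ignore rounding. For any two heights $t \ne t'$, the pair
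$(y(t),y(t'))$ is an invertible linear function of $(y_0,y_1)$. So any affine
function $\phi$ of $(y_0,y_1)$ has the form $\lambda(y(t))+\lambda'(y(t'))$,
and any two consecutive instructions can be chosen to perform $u \add \phi$.
Consider the following block of twelve instructions, read row by row:
\[ \begin{array}{llll}
u \add \phi, & z \add g(u), & u \sub \phi, & c \add a\,z\,g(u), \\
u \add \phi, & z \sub g(u), & u \sub \phi, & c \sub a\,z\,g(u).
\end{array} \]
If $z \in [2,k-2]$ initially, then $z$ stays in $[1,k-1]$. The block restores
$u$ and $z$, and it adds $a\,g(u+\phi)g(u)$ to $c$. One block with $g=\cos$ and
one with $g=\sin$ together add $a\cos\phi$, whatever the value of $u$.
Concatenate these pairs of blocks for $\phi=\phi_j$ and $a=ha_j$ from
Lemma~\ref{l:fourier}. The result has $G=24J$ instructions, and it adds
$h\sgn(v)$ to $c$ with error at most $h/8$.

Now let $Q=16k^2G^3$, and run the exact and rounded programs from the same
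state. Their values of $u$ always differ by at most $2\pi G/Q$. Hence their
values of $z$ differ by at most
\[ G\,\frac{k+2\pi G}{Q} \le \frac{8kG^2}{Q} < 1. \]
In particular, the rounded $z$ never wraps around its circle. Finally, their
values of $c$ differ by at most
\[ G\,\frac{1+8kG^2+2\pi kG}{Q} \le \frac{16kG^3}{Q} = \frac h8. \qedhere \]
\end{proof}

\subsection{The cover and its screens}

Call the copy of a facet at height $t_i$ in its slab a \emph{wall}. On each
wall, the rounded instruction is a permutation that is locally constant in
$y$, apart from finitely many level sets of a nonconstant affine function. Let
$B \subset M$ be the union of all these level sets. It is a finite union of
convex polytopes of dimension at most $n-2$.

In the open manifold $M^\circ = M \smallsetminus (N \cup B)$, the walls are
disjoint, closed, two-sided hypersurfaces. Take $Q^3$ copies of $M^\circ$, one
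for each state, and cut them along the walls. Reglue them so that crossing a
wall upward applies its permutation. The result is a covering space
$M' \to M^\circ$ of degree $Q^3$, with a hyperbolic metric. Every point of $M'$
that is not over a wall has a state.

Call a state \emph{forbidden} if $z \notin [2,k-2]$, or if $c$ is in the arc
$[0,2h]$. The proportion of forbidden states is at most $C/k$. The
\emph{screens} are the lifts of the tops and bottoms of all slabs to the sheets
with forbidden states. They form a closed hypersurface $W \subset M'$, and
\begin{equation}\label{e:screens}
|W| \le CQ^3|M|/k.
\end{equation}

\begin{lemma}\label{l:short}
Every geodesic in $M' \smallsetminus W$ has length at most $3k+6$.
\end{lemma}

\begin{proof}
Suppose that one is longer. Its projection to $M$ avoids $N$. After a piece of
length $k+2$ is removed from each end, the projection still has at least $k$
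facet crossings, and they are good. By Lemma~\ref{l:run}, at least $k/4$
consecutive ones have a common sign $\eps$.

Consider the corresponding passages through slabs. The state is constant
between passages, and it is not forbidden at either end of a passage. By
Lemma~\ref{l:program}, an upward passage changes $c$ by $h\eps$, with error at
most $h/4$. For a downward passage, apply that lemma to the reversed geodesic
and use \eqref{e:odd}; the conclusion is the same.

So $c$ moves around $\R/\Z$ in a fixed direction, in steps of size between
$3h/4$ and $5h/4$. The total distance is at least $(k/4)(3h/4)=3/2$. At the end
of some step $c \in [0,2h]$, and there the geodesic meets $W$. This is a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:negative}, second part]
For a closed set $E$ and $s>0$, let $\chi_{E,s}$ be the function of the distance
to $E$ which is $0$ up to distance $s$, is $1$ from distance $2s$ on, and is
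linear in between. Let $\chi$ be the product of $\chi_{W,s'}$ with the lifts to
$M'$ of $\chi_{\Sigma,2\delta}$ and $\chi_{B,s}$. It has compact support in
$M' \smallsetminus W$.

The $4\delta$-neighborhood of $\Sigma$ has volume at most $C\delta^2|M|$, so
$\int_M|\nabla\chi_{\Sigma,2\delta}| \le C|M|/k$. Since $B$ has codimension
$2$, we have $\int_M|\nabla\chi_{B,s}| \to 0$ as $s \to 0$. For fixed $s$ and
small $s'$, the factor $\chi_{W,s'}$ contributes at most $5|W|$ to
$\int|\nabla\chi|$. Choose $s$ and then $s'$ small, and smooth $\chi$ slightly.
By \eqref{e:screens}, we obtain
\[ \int_{M'}|\nabla\chi| \le CQ^3|M|/k, \qquad
    |\{\chi=1\}| \ge Q^3|M|/2. \]
By the coarea formula and Sard's theorem, some superlevel set of $\chi$ is a
domain in $M' \smallsetminus W$ whose ratio of boundary volume to volume is at
most $C/k$. One of its components $\Omega$ satisfies the same bound.

By Lemma~\ref{l:short} and \eqref{e:base}, two geodesics in $\Omega$ with the
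same endpoints project to geodesics in $M$ that are shorter than $\inj(M)$.
The projections coincide, and so do the geodesics. Thus $\Omega$ has unique
geodesics. Moreover $|\Omega| \le Q^3|M| \le e^{Ck}$, while \eqref{e:jensen}
and $\bar\ell \ge k/C$ show that $|\Omega| \to \infty$ as $k \to \infty$.
Therefore
\[ |\dOmega| \le \frac{C|\Omega|}{k} \le \frac{C'|\Omega|}{\log|\Omega|}. \]
Since $I_{n,-1}(V) \ge (n-1)V$, these manifolds violate \eqref{e:sharp} for
large $k$. Rescaling gives counterexamples for every $\kappa<0$.
\end{proof}

\section{Proofs of the positive results}

\subsection{A Plateau problem in the cone}

Let $Y$, $Z$, and $r$ be as in Theorem~\ref{th:fill}. Let $X$ be the Euclidean
cone over $Y$, with radial coordinate $t$ and metric
\[ d\big((t,y),(t',y')\big)^2
    = (t-t')^2 + 4tt'\sin\Big(\frac{\min(d_Y(y,y'),\pi)}2\Big)^2. \]
By Berestovskii's theorem, $X$ is a complete $\CAT(0)$ space
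\cite[II.3.14]{BH}. Let $P(t,y)=y$ be the radial projection, which is Lipschitz
on compact sets that avoid the apex. The inclusion of $Y$ as $\{t=1\}$
preserves metric differentials and hence mass, so we regard $Z$ as a cycle in
$X$.

Let $T$ be a least-mass filling of $Z$ in $X$, with compact support
(Theorem~\ref{th:plateau}). By Theorem~\ref{th:cat0},
\begin{equation}\label{e:total}
\mass(T) \le \beta_n\sin(r)^n.
\end{equation}
Let $\theta \in [0,1]$ be the norm of the tangential gradient of $t$ on $T$.
The formula for $d$ shows that the inner product on almost every tangent space
of $T$ is $\dd t^2+t^2G_P$. In a suitable orthonormal basis,
\begin{equation}\label{e:forms}
\dd t^2 = \operatorname{diag}(\theta^2,0,\dots,0), \qquad
t^2G_P = \operatorname{diag}(1-\theta^2,1,\dots,1).
\end{equation}
So the Jacobian of $P$ on $T$ is
\[ J_P = t^{-n}\sqrt{1-\theta^2}. \]
The radial retraction onto $\{t \le 1\}$ fixes $Z$ and has Jacobian $J_P<1$
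where $t>1$. By minimality, $T$ is supported in $\{t \le 1\}$.

All of our estimates involve three measures on $[0,1]$,
\[ m_i = t_\#\big(\theta^i\|T\|\big), \qquad i=0,1,2. \]
None of them has an atom at $0$, and $m_1$ and $m_2$ have no atoms at all.
Define $m(s)$ and $w(s)$ for $0<s \le 1$, and a number $w_*$, by
\[ m(s) = m_0([0,s)) = \beta_ns^nw(s)^n, \qquad \mass(T) = \beta_nw_*^n. \]
The function $w$ is left-continuous. We treat $w_*$ as its right limit at
$s=1$.

\begin{lemma}\label{l:monotone}
As measures on $(0,1]$,
\begin{align}
\dd m_2 &= \omega_{n-1}s^{n-1}w^n\,\dd s, \label{e:m2} \\
\dd(\beta_nw^n) &= s^{-n}(\dd m_0-\dd m_2). \label{e:mono}
\end{align}
In particular, $w$ is non-decreasing, and $w \le w_* \le \sin(r)$.
\end{lemma}

\begin{proof}
Let $\psi$ be a smooth function on $[0,\infty)$ that is constant near $0$ and
vanishes on a neighborhood of $[1,\infty)$. For small $\eps$ of either sign,
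the Lipschitz map $(t,y) \mapsto (t+\eps t\psi(t),y)$ fixes $Z$. By
\eqref{e:forms}, its Jacobian on $T$ is
\begin{multline*}
(1+\eps\psi)^{n-1}
    \sqrt{(1+\eps\psi)^2(1-\theta^2)+(1+\eps\psi+\eps t\psi')^2\theta^2} \\
= 1+\eps(n\psi+t\psi'\theta^2)+O(\eps^2),
\end{multline*}
uniformly. Minimality and \eqref{e:push} give
\[ 0 = \int n\psi\,\dd m_0 + \int s\psi'\,\dd m_2
    = \int \psi'\cdot\big(s\,\dd m_2-n\,m(s)\,\dd s\big). \]
Since $\psi'$ can be any test function on $(0,1)$, we obtain
$s\,\dd m_2 = n\,m(s)\,\dd s$, which is \eqref{e:m2}. The product rule for
$s^{-n}m(s)$ then gives \eqref{e:mono}. Its right side is non-negative because
$\theta \le 1$, and $w_* \le \sin(r)$ by \eqref{e:total}.
\end{proof}

\begin{lemma}\label{l:key}
We have $\dd m_2 \le w\,\dd m_1$ on $(0,1]$. Moreover, $T$ is supported in
$\{t \ge \cos(r)\}$.
\end{lemma}

\begin{proof}
For almost every $s<1$, the current $T\res\{t<s\}$ is a least-mass filling of
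the slice $T_s$, since a better one could be substituted into $T$.
Theorem~\ref{th:cat0} gives $\mass(T_s) \ge \omega_{n-1}(sw)^{n-1}$. By
\eqref{e:slice} and \eqref{e:m2},
\[ w\,\dd m_1 \ge w\,\mass(T_s)\,\dd s
    \ge \omega_{n-1}s^{n-1}w^n\,\dd s = \dd m_2. \]

Since $2w\theta \le w^2+\theta^2$, it follows that
$2\,\dd m_2 \le w^2\,\dd m_0+\dd m_2$, that is, $\dd m_2 \le w^2\,\dd m_0$.
Let $\rho(s)=sw(s)$, so that $m=\beta_n\rho^n$. Comparing absolutely continuous
parts, we get $\rho\rho' \ge s$ almost everywhere that $\rho>0$. Since $\rho$
is non-decreasing, $\rho(s)>0$ implies
\[ \sin(r)^2 \ge \rho(1)^2 \ge \rho(s)^2+1-s^2 > 1-s^2. \]
Hence $m(\cos(r))=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:fill}}

By Lemma~\ref{l:key}, $S=P_\#T$ is a compactly supported integral current in
$Y$, and $\del S=Z$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{e:cs}
\sqrt{1-\theta^2}\,\sqrt{1-w^2} \le 1-\theta w,
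\end{equation}
with equality only when $\theta=w$. Using \eqref{e:push}, \eqref{e:cs},
Lemma~\ref{l:key}, and \eqref{e:mono} in turn, we obtain
\begin{equation}\label{e:chain}
\begin{aligned}
\mass(S) &\le \int J_P\,\dd\|T\|
    \le \int_{(0,1]}\frac{\dd m_0-w\,\dd m_1}{s^n\sqrt{1-w^2}}
    \le \int_{(0,1]}\frac{\dd m_0-\dd m_2}{s^n\sqrt{1-w^2}} \\
&= \int_{(0,1]}\frac{\dd(\beta_nw^n)}{\sqrt{1-w^2}}
    \le \omega_{n-1}\int_0^{\sin(r)}\frac{x^{n-1}\,\dd x}{\sqrt{1-x^2}}.
\end{aligned}
\end{equation}
The last step is a change of variables. If $w$ jumps, then the integrand on the
left uses the value before the jump, which is the smallest one. So the
inequality still holds, and it is strict. The right side of \eqref{e:chain}
equals $\omega_{n-1}\int_0^r\sin(x)^{n-1}\,\dd x$. \qed

\subsection{Proof of Theorem~\ref{th:positive}}

Rescale so that $\kappa=1$, and let $V(r)$ be the volume of a spherical cap of
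radius $r$. We use G\"unther's theorem \cite[Sec.~III.4]{Chavel}: if $K \le 1$,
then a ball of radius $r \le \pi$ within the injectivity radius of its center
has volume at least $V(r)$, with equality only if it is isometric to the cap.
In particular, $|M| \ge \omega_n$ if $M$ is closed, so a nonempty $\Omega$ has
nonempty boundary.

Since $I_{n,1} \le \omega_{n-1}$, we may assume that
$|\dOmega| = \omega_{n-1}\sin(r)^{n-1}$ with $0<r<\pi/2$. Orient $\Omega$, and
let $[\Omega]$ be its current. Theorem~\ref{th:fill} provides $S$ with
$\del S=\del[\Omega]$ and $\mass(S) \le V(r) < \omega_n/2$.

The difference $S-[\Omega]$ is a compactly supported integral $n$-cycle in $M$,
and its mass is less than $\omega_n$. By the constancy theorem, a nonzero such
cycle exists only if $M$ is closed and orientable, and then its mass is at
least $|M| \ge \omega_n$. So $S=[\Omega]$ and $|\Omega| \le V(r)$. Since
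$I_{n,1}$ increases on $[0,\omega_n/2]$, we conclude that
$I_{n,1}(|\Omega|) \le I_{n,1}(V(r)) = |\dOmega|$. \qed

\subsection{Proof of Theorem~\ref{th:equality}}

We keep the notation above. Now $|\Omega|=V(r)$ with $r<\pi/2$, and
$S=[\Omega]$, so every step of \eqref{e:chain} is an equality. Thus $w$ has no
jumps, $w_*=\sin(r)$, and $\theta=w(t)$ almost everywhere. Also, equality of
the total masses in \eqref{e:push} gives
\begin{equation}\label{e:nocancel}
P_\#(J_P\|T\|) = \nu_\Omega.
\end{equation}
It follows that $\dd m_2=w^2\,\dd m_0$. Where $\rho>0$, the function $\rho$ is
then locally absolutely continuous with $\rho\rho'=s$. With $h=\cos(r)$, this
gives
\[ w(s) = \sqrt{1-h^2/s^2} \qquad (h \le s \le 1). \]

Divide $T$ into pieces according to the value of $t$. The projections of the
pieces have integer multiplicities and add up to $[\Omega]$. By
\eqref{e:push} and \eqref{e:nocancel}, their masses add up to $|\Omega|$, so
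they do not cancel. Hence
\[ P_\#(T\res\{t<s\}) = [\Omega_s] \]
for an increasing family of subsets $\Omega_s \subseteq \Omega$, with
$|\Omega_s|>0$ when $s>h$. For almost every $s<1$ we have
$\del[\Omega_s]=P_\#T_s$, and so $\|\del[\Omega_s]\| \le s^{1-n}P_\#\|T_s\|$.

Let $\sigma(s)=\arccos(h/s)$, so that $\sigma(h)=0$, $\sigma(1)=r$, and
$\sigma'=\sqrt{1-w^2}/(sw)$. Define
\[ f = \int_h^1 \mathbf{1}_{\Omega_s}\,\sigma'(s)\,\dd s. \]
By \eqref{e:slice} and \eqref{e:nocancel}, the total variation of $f$,
including any jump along $\dOmega$, satisfies
\[ |Df| \le P_\#\big(\sigma'(t)\,t^{1-n}\theta\,\|T\|\big)
    = P_\#(J_P\|T\|) = \nu_\Omega. \]
So $f$ is $1$-Lipschitz on $\Omega$ and vanishes on $\dOmega$. On $\Omega_s$ we
have $f \ge r-\sigma(s)$, which tends to $r$ as $s \to h$. By compactness, some
point of $\Omega$ is at distance at least $r$ from $\dOmega$.

The open ball of radius $r$ about this point lies in the interior of $\Omega$.
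It is within the injectivity radius, because $M$ is $\CAT(1)$. By G\"unther's
theorem its volume is at least $V(r)=|\Omega|$. So $\Omega$ is the closure of
this ball, and it is isometric to the cap. \qed

\section{Closing questions}

For $\kappa \ge 0$, Conjecture~\ref{c:kk} is true when $n \in \{2,4\}$ and
false when $n \ge 11$. The quotient shell in the proof of
Theorem~\ref{th:shell} just fails to be a counterexample when $n=10$.

\begin{question}
Is Conjecture~\ref{c:kk} true for $\kappa \ge 0$ when $n=3$ or
$5 \le n \le 10$?
\end{question}

The case $n=3$ and $\kappa=0$ is also asked in \cite[Sec.~9]{KK}. In high
dimensions, the two bounds of Theorem~\ref{th:order} differ by a factor of
about $4.2$.

\begin{question}
Does $\sqrt n\,\gamma_n$ converge, and if so, to what?
\end{question}

Orientability enters Theorem~\ref{th:positive} only because
Theorem~\ref{th:cat0} concerns integral cycles.

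\begin{question}
Does Theorem~\ref{th:fill} hold for cycles modulo $2$?
\end{question}

\end{document}
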